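\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate[1]{label=(\roman*)}

\newcommand{\oC}{\mathrm{C}}
\newcommand{\oH}{\mathrm{H}}
\newcommand{\oB}{\mathrm{B}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Imm}{\mathrm{Imm}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\hofib}{\mathrm{hofib}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfN}{\mathbf{N}}
\newcommand{\bfS}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\lra}{\longrightarrow}

\newtheorem{bigthm}{Theorem}
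\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{nrem}{Remark}

\begin{document}

\title{The concordance stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the stabilisation map for smooth concordances of a compact manifold of dimension $d\ge7$ is $(d-5)$-connected, and $(d-4)$-connected if the manifold is simply connected. This triples the range of Igusa's stability theorem and is optimal for discs of dimension at least $10$. In particular, the delooped concordance space of a $d$-disc agrees with the looped smooth Whitehead space of a point in degrees below $d-3$, without localising. The proof combines multiple disjunction with parametrised surgery in the cobordism category of manifolds with boundary.
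\end{abstract}

\maketitle

A \emph{concordance} of a compact smooth $d$-manifold $M$ is a diffeomorphism of $M\times[0,1]$ that is the identity near $M\times\{0\}\cup\partial M\times[0,1]$. Concordances form a topological group $\oC(M)$, and taking products with $J=[-1,1]$ defines the \emph{stabilisation map}
\[s_M\colon \oC(M)\lra\oC(M\times J).\]
Waldhausen, Jahren, and Rognes \cite{WJR} describe the colimit of these maps in terms of algebraic $K$-theory. How much this says about $\oC(M)$ depends on the \emph{concordance stable range} $\phi(M)$, the largest $k$ such that $s_{M\times J^r}$ is $k$-connected for all $r\ge0$. Igusa \cite{Igusa} proved that $\phi(M)\ge\min(\frac{d-4}{3},\frac{d-7}{2})$, and to our knowledge this is still the best integral bound, even for discs.

Longer ranges are known after localisation. Krannich \cite[Thm\,A]{Krannich} related $\oB\oC(D^{2n})$ to $\Omega_0^{\infty+1}K(\bfZ)$ by a zig-zag that is $p$-locally $\min(2n-4,2p-4-n)$-connected for $n>3$. Krannich and Randal-Williams \cite[Cor.\,B]{KRW} showed that the rational analogue of $\phi(D^d)$ is $d-4$ for $d\ge10$. Goodwillie, Krannich, and Kupers \cite[Cor.\,C]{GKK} extended this to simply connected spin manifolds, and Lobo Fernandes and Mu\~noz-Ech\'aniz \cite{LFM} treat spin manifolds with fundamental group $\bfZ$, again rationally. Our main result holds integrally and for all manifolds.

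\begin{bigthm}\label{thm:main}
Let $M$ be a compact smooth manifold of dimension $d\ge7$.
\begin{enumerate}
\item The map $s_M\colon\oC(M)\to\oC(M\times J)$ is $(d-5)$-connected.
\item If $M$ is simply connected, then $s_M$ is $(d-4)$-connected.
\end{enumerate}
\end{bigthm}

\begin{nrem}\
\begin{enumerate}
\item Part (ii) is optimal. If $M$ is simply connected and spin and $d\ge10$, then $\pi_{d-3}(\oC(M\times J),\oC(M))\otimes\bfQ\neq0$ by \cite[Cor.\,B]{KRW} and \cite[Cor.\,C]{GKK}. Hence $\phi(M)=d-4$ for these manifolds.
\item It follows that part (i) can be improved by at most one. According to the preprint \cite[Thm\,C]{LFM} it cannot be improved at all, because $s_M$ fails to be rationally $(d-4)$-connected for spin manifolds with fundamental group $\bfZ$. We neither use nor confirm that result; see Remark~\ref{rem:final}.
\item Of Igusa's theorem we only use that $s_M$ is surjective on path components.
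\end{enumerate}
\end{nrem}

\subsection*{Concordances and algebraic $K$-theory}
The space $\oH(M)$ of $h$-cobordisms on $M$ has $\oB\oC(M)$ as its base point component. By \cite{WJR}, its stabilisation is
\[\Omega^{\infty+1}\Wh^{\Diff}(M)=\Omega^\infty\hofib\big(\Sigma^\infty_+M\to A(M)\big).\]
Theorem~\ref{thm:main} therefore has the following consequence.

\begin{bigcor}\label{cor:K}
For $d\ge7$, the map $\oH(M)\to\Omega^{\infty+1}\Wh^{\Diff}(M)$ is $(d-4)$-connected, and it is $(d-3)$-connected if $M$ is simply connected. In particular, there is a $(d-3)$-connected map
\[\oB\oC(D^d)\lra\Omega^{\infty}\hofib\big(\bfS\to K(\bfS)\big).\]
\end{bigcor}

The linearisation $K(\bfS)\to K(\bfZ)$ is $p$-locally $(2p-2)$-connected \cite{WaldhausenI}, and $\pi_i\bfS_{(p)}$ vanishes for $0<i<2p-3$. This gives a strengthening of \cite[Thm\,A]{Krannich}, in which the dimension may be odd and the bound involving the prime no longer depends on the dimension.

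\begin{bigcor}\label{cor:zigzag}
For $d\ge7$ and all primes $p$, both maps in the zig-zag
\[\oB\oC(D^d)\lra\Omega_0^\infty\hofib\big(\bfS\to K(\bfZ)\big)\longleftarrow\Omega_0^{\infty+1}K(\bfZ)\]
are $p$-locally $\min(d-3,2p-4)$-connected.
\end{bigcor}

Other results that are stated in the concordance stable range improve in the same way, for instance Weiss and Williams' description of the difference between block diffeomorphisms and diffeomorphisms \cite{WW}.

\subsection*{Idea of proof}
Let $\cC_n$ be the category of cobordisms between $n$-manifolds with boundary, equipped with a tangential structure modelled on $M$. By a theorem of Genauer \cite{Genauer}, its classifying space does not depend on $n$. The proof has three steps.
\begin{enumerate}
\item We show that the classifying space does not change when we restrict to objects and morphisms built from handles of index at most $2$ (Section~\ref{sec:surgery}). Handles are removed by drilling out their cocores. These have codimension as low as $3$, so general position is not available. We use multiple disjunction instead (Section~\ref{sec:discs}).
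\item For manifolds built from such handles, crossing with $J$ changes the moduli spaces in a range of about $d$ only through the failure of concordance stability.
\item The first such failure would define a nonzero relative homology class for the classifying spaces of the two restricted categories. This contradicts the first step (Section~\ref{sec:proof}).
\end{enumerate}
The additional degree in the simply connected case is gained in Section~\ref{sec:last}.

The idea of studying $h$-cobordisms through moduli spaces of handlebodies is due to Waldhausen \cite{WaldhausenManifold} and, in a fixed dimension, to Krannich \cite{Krannich}. The first step is modelled on the parametrised surgery of Galatius and Randal-Williams \cite{GRW} and its versions with boundary by Botvinnik and Perlmutter \cite{BP} and Lobo Fernandes \cite{LF}, which stop at the middle dimension. An algebraic counterpart is the weight theorem of Hebestreit and Steimle \cite{HS}. Section~\ref{sec:last} imitates the vanishing theorems for polynomial functors of Betley \cite{Betley} and Pirashvili. The main external inputs are the disjunction and stability theorems of \cite{GoodwillieThesis,GK,GKK}.

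\tableofcontents

\section{Preliminaries}

\subsection{Cubes and handles}
Manifolds are smooth, and they are compact except when we remove submanifolds. Corners are rounded without comment, and $I=[0,1]$. A cube of spaces is \emph{$k$-cartesian} if the map from its initial vertex to the homotopy limit of the other vertices is $k$-connected. The homotopy fibres of this map are the \emph{total fibres}. We freely use the rules for cubes in \cite[§1]{CalcII}.

A \emph{cobordism from $A$ to $F$} is a manifold $W$ with $\partial W=A\cup(\partial A\times I)\cup F$. It has \emph{handle dimension $\le p$} (relative to $A$) if it is obtained from $A\times I$ by attaching handles of index at most $p$. If no $A$ is specified, then $A=\varnothing$. Handle dimension $\le p$ implies that $(W,F)$ is $(\dim W-p-1)$-connected. For $p\ge3$ the converse holds \cite[Thm\,3]{Wall}; we refer to this as \emph{Wall's theorem}.

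\subsection{Disjunction}
Let $Y$ be a $k$-manifold. For a submanifold $P\subset Y$, let $\CE(P,Y)$ be the space of concordance embeddings $P\times I\to Y\times I$. These are standard near $P\times\{0\}\cup(P\cap\partial Y)\times I$ and send $P\times\{1\}$ to $Y\times\{1\}$. Let $Q_1,\dots,Q_r\subset Y$ be disjoint submanifolds of handle dimensions $q_i\le k-3$ relative to $Q_i\cap\partial Y$. Write $Q_S=\bigcup_{i\in S}Q_i$ and $\Sigma=\sum_i(k-q_i-2)$.

\begin{thm}\label{thm:disj}
Let $P$ have handle dimension $p\le k-3$ relative to $\partial_0P\subset\partial P$.
\begin{enumerate}
\item Fix an embedding of $\partial_0P$ in $\partial Y$ that misses the $Q_i$. For $r\ge1$, the cube $S\mapsto\Emb(P,Y\setminus Q_S)$ of spaces of embeddings extending it is $(1-p+\Sigma)$-cartesian.
\end{enumerate}
Suppose now that $P\subset Y$ is disjoint from the $Q_i$ and that $\partial_0P=P\cap\partial Y$.
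\begin{enumerate}[resume]
\item The cube $S\mapsto\CE(P,Y\setminus Q_S)$ is $(k-p-2+\Sigma)$-cartesian. In the case $r=0$, this says that $\CE(P,Y)$ is $(k-p-3)$-connected.
\item The stabilisation map $\CE(P,Y)\to\CE(P\times J,Y\times J)$ is $(2k-p-5)$-connected.
\item If $Y$ is simply connected and $P$ is a neat $p$-disc, then $\CE(P,Y)$ is $(k-p-2)$-connected.
\end{enumerate}
\end{thm}

Part (i) is \cite[Thm\,A]{GK}; it does not assume that an embedding of $P$ exists. Part (ii) is \cite[Thm\,D]{GoodwillieThesis} in the form recalled in \cite[§2.5]{GKK}. It includes Hudson's theorem that $\CE(P,Y)$ is connected. Part (iii) is \cite[Thm\,A]{GKK}. Part (iv) follows from two facts. The scanning map $\CE(D^p,Y)\to\Omega\CE(D^{p-1},Y)$ is $2(k-p-2)$-connected \cite[§2.6]{GKK}, and there is a $(2k-5)$-connected map $\CE(*,Y)\to\Omega^2Q(S^k\wedge\Omega Y)$ \cite[Lem.\,3.16]{CalcI}.

\subsection{Tangential structures and crossing changes}
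Fix a connected manifold $M$ of dimension $d\ge7$, and let $n\in\{d,d+1\}$. A \emph{$\theta$-structure} on an $(n+1)$-manifold $W$ is a bundle map $TW\to TM\oplus\bfR^{n+1-d}$. For an $n$-manifold $N$, such as part of $\partial W$, we use the same term for a bundle map $TN\oplus\bfR\to TM\oplus\bfR^{n+1-d}$. Crossing with $J$ turns structures for $n=d$ into structures for $n=d+1$.

Let $U$ and $Y$ be $\theta$-manifolds of the same kind and dimension $k$. Suppose that $U$ has handle dimension $\le p$, with $p\in\{1,2\}$, relative to a part of its boundary on which all maps to $Y$ are fixed. We write $\Emb^\theta(U,Y)$ and $\Imm^\theta(U,Y)$ for the spaces of embeddings and immersions together with a path between the two resulting $\theta$-structures on $U$. We write $\Map_{/M}(U,Y)$ for the derived space of maps over $M$.

Assume $k-2p\ge3$ and fix a base point embedding. A \emph{crossing change} is a based family of immersions parametrised by $D^{k-2p}$ in which the spine of $U$ is embedded except for a single transverse double point. This double point occurs at an interior parameter and lies on cores of $p$-handles. It determines a homotopy class of paths in $Y$ between these cores. Every class of paths occurs, by pushing a finger along the path. Dax's theorem \cite{Dax} (see also \cite[§4.1]{KT}) says that counting double points identifies $\pi_{k-2p}(\Imm,\Emb)$ with a quotient of the free abelian group on the classes of paths. A crossing change has two \emph{lifts} to a family of embeddings $U\times J\to Y\times J$, obtained by moving one of the two sheets up or down in $J$.

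\begin{lem}\label{lem:gp}\
\begin{enumerate}
\item The map $\Emb^\theta(U,Y)\to\Map_{/M}(U,Y)$ is $(k-2p-1)$-connected.
\item The map $\Emb^\theta(U,Y)\to\Emb^\theta(U\times J,Y\times J)$ is $(k-2p-1)$-connected. Given one crossing change for each class of paths, their lifts generate its $(k-2p)$th relative homotopy group.
\end{enumerate}
\end{lem}

\begin{proof}
The map $\Emb^\theta\to\Imm^\theta$ is a base change of $\Emb\to\Imm$, which is $(k-2p-1)$-connected by general position. By immersion theory, $\Imm^\theta\to\Map_{/M}$ is an equivalence for structures on the tangent bundle. It is $(k-p-1)$-connected for structures on the once stabilised tangent bundle. Since $k-p-1\ge k-2p$, both connectivity statements follow.

Put $i=k-2p$, omit $\theta$, and indicate the spaces for $U\times J$ by a prime. In the exact sequence
\[\pi_{i+1}(\Imm',\Emb')\lra\pi_i(\Emb',\Emb)\lra\pi_i(\Imm',\Emb),\]
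the right-hand group is a quotient of $\pi_i(\Imm,\Emb)$, so it is generated by the images of the lifts. The linear homotopy between the two lifts of a crossing change is a crossing change in $Y\times J$ along the same path. Hence the differences of the lifts generate the image of the left-hand group.
\end{proof}

\subsection{Spaces of $h$-cobordisms}
For a $d$-manifold $X$, let $\oH(X)$ be the moduli space of $h$-cobordisms on $X$. Crossing with $J$ defines a map $\oH(X)\to\oH(X\times J)$ that deloops $s_X$. It is bijective on $\pi_0$ by the $s$-cobordism theorem, and surjective on $\pi_1$ by \cite{Igusa} since $d\ge7$. For $i\ge2$ we put
\[\Pi_i(X)=\pi_i\big(\oH(X\times J),\oH(X)\big).\]
This is functorial in codimension zero embeddings. Theorem~\ref{thm:main} says that $\Pi_i(X)=0$ for $i\le d-4$, and also for $i=d-3$ if $X$ is simply connected.

\begin{lem}\label{lem:tau}
Let $2\le i\le d-2$.
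\begin{enumerate}
\item If $Y$ is obtained from $X$ by attaching handles of index at least $3$, then $\Pi_i(X)\to\Pi_i(Y)$ is an isomorphism.
\item For $d$-dimensional $\theta$-manifolds $X$, there are homomorphisms $\tau\colon\Pi_i(X)\to\Pi_i(M)$ that are natural in $\theta$-embeddings. For $X=M$, the map $\tau$ is the identity.
\end{enumerate}
\end{lem}

\begin{proof}
The closed complement $P$ of $X$ in $Y$ has handle dimension $\le d-3$ relative to $P\cap\partial Y$. Part (i) follows from the fibre sequence $\CE(P,Y)\to\oB\oC(X)\to\oB\oC(Y)$ and Theorem~\ref{thm:disj}\,(iii); see also \cite[Cor.\,B]{GKK}.

For (ii), let $X^{(2)}\subset X$ be the union of the handles of index $\le2$ in a handle decomposition. As $\Map_{/M}(X^{(2)},M)$ is contractible, Lemma~\ref{lem:gp} shows that $\Emb^\theta(X^{(2)},M)$ is nonempty and connected. Define $\tau$ as $\Pi_i(X)\cong\Pi_i(X^{(2)})\to\Pi_i(M)$. By general position, every embedding $X\to Y$ is isotopic to one that takes $X^{(2)}$ into $Y^{(2)}$. This shows naturality and independence of the decomposition.
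\end{proof}

\section{Discs with moving boundary}\label{sec:discs}
Throughout this section, $W$ is a cobordism from $A$ to $F$ of dimension $D\ge6$. We fix $0\le j\le D-3$ such that $(W,F)$ is $(j-1)$-connected, and consider two kinds of \emph{systems} in $W$.
\begin{itemize}
\item A \emph{system of $g$ discs} is a neat embedding of $g$ copies of $D^j$ with boundary in $F$.
\item A \emph{cylinder} on a given neat $(j-1)$-dimensional submanifold $P^0\subset A$ is a neat embedding of $P^0\times I$ that is standard on $P^0\times\{0\}\cup\partial P^0\times I$ and sends $P^0\times\{1\}$ to $F$.
\end{itemize}
In both cases the part in $F$ is allowed to move. Fix one of the two kinds, and a type for each $t\in\bfN$: either numbers $g(t)$ or pairwise disjoint submanifolds $P^0_t$. For finite $T\subset\bfN$, let $E(T)$ be the space of families $(P_t)_{t\in T}$ of pairwise disjoint systems of these types.

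\begin{prop}\label{prop:cartesian}
For $|T|\ge2$, the cube $T\supset S\mapsto E(S)$ is $1$-cartesian.
\end{prop}

The proof requires three lemmas.

\begin{lem}\label{lem:complement}
If $P$ is a system, then $(W\setminus P,F\setminus P)$ is $(j-1)$-connected.
\end{lem}

\begin{proof}
As $P$ has codimension at least $3$, removing it changes neither components nor fundamental groups of $W$ and $F$. With arbitrary local coefficients, the Thom isomorphism identifies $H_i(F,F\setminus P)\to H_i(W,W\setminus P)$ with $H_{i-D+j}(P\cap F)\to H_{i-D+j}(P)$. This is an isomorphism for $i\le j+1$. Hence $H_i(W\setminus P,F\setminus P)\cong H_i(W,F)$ for $i\le j$, and the Hurewicz theorem applies.
\end{proof}

Call a system of discs \emph{trivial} if it is isotopic to a union of standard discs in disjoint half-balls at $F$.

\begin{lem}\label{lem:pi0}\
\begin{enumerate}
\item There is a cylinder on every $P^0$.
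\item Let $P$ and $P'$ be systems of discs, or cylinders on disjoint submanifolds. Then $P$ is isotopic to a system disjoint from $P'$.
\item If $W$ has handle dimension $\le D-j-1$, then every system of discs is trivial.
\end{enumerate}
\end{lem}

\begin{proof}
By Wall's theorem, $W$ has a spine $K$ of dimension $\le D-j$ relative to $A$. The closed complement $V$ of a regular neighbourhood $U$ of $A\cup K$ is a product $F\times I$. Generically $P^0$ misses $K$, which proves (i).

Part (ii) is general position if $j\le2$, so let $j\ge3$. Generically $P\cap P'$ has codimension at least $3$ in both systems, and $K$ meets $P\cup P'$ transversely in finitely many points outside $P\cap P'$. After adding whiskers to $K$, every disc meets $K$. If $U$ is thin, then $P\cap U$ and $P'\cap U$ are disjoint. They consist of small balls and, for cylinders, a collar of the bottom.

Choose disjoint arcs in $P\cap V$ and $P'\cap V$ that miss $P\cap P'$ and join these pieces to a tree within each component. Since $V$ is a product, each arc bounds a $2$-disc together with an arc in $U\cap V$. As $D\ge6$ and $j\le D-3$, we may assume that these $2$-discs are disjointly embedded and meet $P\cup P'$ only in the chosen arcs. Adding neighbourhoods of the $2$-discs to $U$ does not change the isotopy class of $U$. Afterwards every component of $P$ or $P'$ meets $U$ in a single ball or a collar of its bottom. Thus $P\cap V$ and $P'\cap V$ are concordance embeddings in $V\cong F\times I$ that start at disjoint submanifolds. By Hudson's theorem each of them is isotopic, relative to its start, to a product. These products are disjoint. By isotopy extension we can keep $P'$ fixed.

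In (iii) we may choose $K$ of dimension $\le D-j-1$, and then $K$ misses the discs. Add one whisker to $K$ for each disc, ending at its centre. Each disc is now the union of a small ball in $U$ and a concordance embedding in $V$, and the concordance embeddings can be straightened simultaneously by Hudson's theorem.
\end{proof}

\begin{lem}\label{lem:total}
Let $P,P_1,\dots,P_r$ be disjoint systems of the same kind, with $r\ge1$. Let $Y(S)$ be the space of systems of the type of $P$ in $W\setminus P_S$. Then the total fibre of the $r$-cube $Y$ at $P$ is connected.
\end{lem}

\begin{proof}
Restriction to the part of $P$ in $F$ is a fibration from $Y$ to a cube $\partial Y$ of spaces of embeddings into $F\setminus P_S$. Its fibres are cubes of spaces of embeddings with fixed boundary, to which Theorem~\ref{thm:disj}\,(i) applies.

\emph{Step 1: $j\le2$.} In this case $1-j+r(D-j-2)\ge1$. So the fibre cube and $\partial Y$ are both $1$-cartesian by Theorem~\ref{thm:disj}\,(i), and the claim follows.

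\emph{Step 2: cylinders, $j\ge3$.} Remove a tubular neighbourhood of all the cylinders. Regard the result as a cobordism whose side boundary includes the normal sphere bundles. By Lemma~\ref{lem:complement} and Wall's theorem, it has handle dimension $\le D-j$. So there is a submanifold $K\subset W$, disjoint from $F$ and from the cylinders, such that
\begin{itemize}
\item $K$ has handle dimension $\le D-j\le D-3$ relative to $K\cap A$, and
\item the closed complement of $K$ is a product $F\times I$ in which all the cylinders are products.
\end{itemize}
Let $Y_K\subset Y$ be the cube of cylinders that miss $K$. It is equivalent to a cube of spaces of concordance embeddings in $F$. By Theorem~\ref{thm:disj}\,(ii) it is $(r+1)(D-j-2)$-cartesian, so its total fibre is connected.

The $(r+1)$-cube $Y_K\to Y$ fibres over the identity of $\partial Y$. Over every point of the initial vertex, the cube of fibres is a cube as in Theorem~\ref{thm:disj}\,(i) with obstacles $P_1,\dots,P_r$, and $K$. It is $c$-cartesian for
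\[c=1-j+r(D-j-2)+(j-2)=r(D-j-2)-1\ge0.\]
Hence $Y_K\to Y$ is $0$-cartesian. So the map on total fibres is surjective on $\pi_0$, and the claim follows.

\emph{Step 3: discs, $j\ge3$.} Let $b$ and $b_i$ be unions of small $D$-dimensional balls around the centres of the discs of $P$ and $P_i$. Restricting to the germs at the centres fibres $Y$ over a cube of spaces of configurations of points with frames, which is $2$-cartesian by Theorem~\ref{thm:disj}\,(i). So it suffices to consider the fibre, which is the cube of cylinders $P\setminus b$ in $W\setminus(b\cup P_S)$.

Factor its $i$th direction through the three obstacles $\varnothing\subset b_i\subset b_i\cup P_i$. This subdivides the cube into $2^r$ cubes, and its total fibre is an iterated extension of theirs. The cube that uses the second inclusion in every direction is covered by Step 2, applied to the complement of all the balls. Every other cube has a direction with obstacle $b_i$. Its boundary cube is constant in this direction, so its total fibre agrees with that of the cube with fixed boundary. Since $b_i$ has handle dimension $0$, the latter is $(1-j+D-2)$-cartesian, hence $2$-cartesian.
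\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cartesian}]
We induct on $|T|$. Let $\mu_T\colon E(T)\to M_T$ be the map to the homotopy limit over the proper subsets of $T$, and fix $t\in T$. The projection $M_T\to E(T\setminus t)\times E(t)$ is a composite of base changes of the maps $\mu_S$ with $t\in S$ and $2\le|S|<|T|$. By induction it is bijective on $\pi_0$. So $\mu_T$ is surjective on $\pi_0$ by Lemma~\ref{lem:pi0}\,(ii). By isotopy extension, its homotopy fibres are the total fibres of Lemma~\ref{lem:total}, and these are connected.
\end{proof}

Let $\cJ$ be the poset of nonempty finite subsets of $\bfN$. We will use the proposition in the following form, which allows the systems to carry extra data.

\begin{cor}\label{cor:contractible}
Let $\widetilde E(t)\to E(t)$ be maps, with $\widetilde E(t)\neq\varnothing$ for infinitely many $t$. Let $\widetilde E(T)$ be the homotopy pullback of $E(T)\to\prod_{t\in T}E(t)\leftarrow\prod_{t\in T}\widetilde E(t)$. Then the homotopy colimit of $\widetilde E$ over $\cJ^{\mathrm{op}}$ is contractible.
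\end{cor}

\begin{proof}
Discard the $t$ with $\widetilde E(t)=\varnothing$. For $|T|\ge2$, the map from $\widetilde E(T)$ to the homotopy limit over the proper subsets is a base change of $\mu_T$. So these maps are surjective on $\pi_0$ for all $T\in\cJ$. Replace $\widetilde E$ by a Reedy fibrant diagram of simplicial sets. Its matching maps are then surjective.

The homotopy colimit is the realisation of $[p]\mapsto\coprod_{t_0<\dots<t_p}\widetilde E(\{t_0,\dots,t_p\})$. In each simplicial degree this is a semi-simplicial set. Every finite subcomplex of it can be coned off, one simplex at a time, to a vertex over a large $t$. So it is contractible, and hence so is the realisation.
\end{proof}

\section{Cobordisms with handles of small index}\label{sec:surgery}

\subsection{The cobordism category}
Let $\cC_n$ be the symmetric monoidal $\infty$-category whose objects are $n$-manifolds with $\theta$-structure, possibly with boundary. A morphism $N_0\to N_1$ is an $(n+1)$-manifold $W$ with $\theta$-structure that contains $N_0\sqcup N_1$ in its boundary. The morphism space $\cC_n(N_0,N_1)$ is the moduli space of such $W$ relative to $N_0\sqcup N_1$; the rest of the boundary is not fixed.

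We write $\partial^+W$ for the closure of $\partial W\setminus N_0$, and $\partial^hW$ for that of $\partial^+W\setminus N_1$. So $W$ is a cobordism from $N_0$ to $\partial^+W$, and also one from $N_0\sqcup N_1$ to $\partial^hW$. An embedding $N'\subset N$ gives a \emph{restriction morphism} $N\to N'$, namely $N\times I$ with outgoing boundary $N'\times\{1\}$.

\begin{lem}\label{lem:genauer}
The functor $(-)\times J$ induces an equivalence $\oB\cC_d\to\oB\cC_{d+1}$.
\end{lem}

\begin{proof}
Genauer \cite{Genauer} showed that the Pontryagin--Thom map $\oB\cC_n\to\Omega^{\infty-1}\Sigma^\infty_+M$ is an equivalence. On bundles of compact manifolds, viewed as families of endomorphisms of $\varnothing$, its loop map is given by the Becker--Gottlieb transfer (see \cite[§2.2]{RS} and \cite[§5]{Krannich}).

The disc bundle of $TM\oplus\bfR^{n+1-d}$ defines a map of monoids $\coprod_k(M^k)_{h\Sigma_k}\to\cC_n(\varnothing,\varnothing)$. The transfer of a linear disc bundle is its zero section. So by the Barratt--Priddy--Quillen--Segal theorem, the induced map $\oB(\coprod_k(M^k)_{h\Sigma_k})\to\oB\cC_n$ is an equivalence. These maps are compatible with $(-)\times J$.
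\end{proof}

Let $\cC_n^{a,b}$ be the $\infty$-category with the objects of handle dimension $\le a$, and with the components of the morphism spaces consisting of those $W\colon N_0\to N_1$ that have handle dimension $\le b$ relative to $N_0$. It is symmetric monoidal under disjoint union.

\begin{thm}\label{thm:surgery}
The map $\oB\cC_n^{2,2}\to\oB\cC_n$ is an equivalence.
\end{thm}

Since $\cC_n=\cC_n^{n,n+1}$, this follows from the two propositions below. In both we omit the subscript $n$ and put $j=n-l$. Suppose that $W\colon N_0\to N_1$ has handle dimension $\le l+1$ and that $N_1$ has handle dimension $\le l$. Then $(W,\partial^+W)$ and $(\partial^+W,\partial^hW)$ are $(j-1)$-connected. For $l\ge2$, Section~\ref{sec:discs} thus applies with $D=n+1$, both for $F=\partial^+W$ and for $F=\partial^hW$.

\subsection{Surgery on morphisms}
\begin{prop}\label{prop:morphisms}
For $2\le l\le n$, the map $\oB\cC^{l,l}\to\oB\cC^{l,l+1}$ is an equivalence.
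\end{prop}

\begin{proof}
Fix an object $N$. Let $\cR\to\cC^{l,l}$ be the right fibration classified by the presheaf $R=\cC^{l,l+1}(-,N)$. By Quillen's Theorem A \cite[§4.1.3]{Lurie}, it suffices to show that $\oB\cR$ is contractible. The full subcategory $\cR_0\subset\cR$ corresponding to $\cC^{l,l}(-,N)$ has a terminal object. We will show that the identity of $\oB\cR$ factors through $\oB\cR_0$ up to homotopy.

\emph{The resolution.} Fix a $\theta$-structure on the handle $D^{l+1}\times D^j$, and let $S=S^l\times D^j$ be its attaching region. There are two morphisms $h,c\colon\varnothing\to S$ in $\cC^{l,l}$, where $h$ is the handle and $c=S\times I$. Precomposing with $h$ attaches a handle along an incoming copy of $S$. Precomposing with $c$ turns that copy into free boundary.

Choose $g\colon\bfN\to\bfN$ so that it takes every value infinitely often. For finite $T\subset\bfN$, let $S_T$ be the disjoint union over $t\in T$ of $g(t)$ copies of $S$. Using $h$, we obtain a functor $T\mapsto S_T$ on $\cJ$ and maps
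\begin{equation}\label{eq:glue}R(N_0\sqcup S_T)\lra R(N_0).\end{equation}
The cocores of the attached handles form disjoint systems of discs $P_t$, for $t\in T$. Conversely, cutting $W\in R(N_0)$ along such systems gives an element of $R(N_0\sqcup S_T)$, by Lemma~\ref{lem:complement} and Wall's theorem. By isotopy extension, the homotopy fibre of \eqref{eq:glue} over $W$ is therefore the space of disjoint systems $(P_t)_{t\in T}$ in $(W,\partial^hW)$, where each disc is equipped with an extension to a $\theta$-embedding of the handle. Such extensions exist as $M$ is connected.

Call a system \emph{good} if the complement of its tubular neighbourhood has handle dimension $\le l$ relative to $N_0$. Let $R_T(N_0)\subset R(N_0\sqcup S_T)$ be the union of the components in which every $P_t$ is good. This defines a presheaf on $\cC^{l,l}\times\cJ$. Good systems exist: take the cocores of the $(l+1)$-handles in a handle decomposition of $W$, and move their boundaries off $N$ by general position. By Corollary~\ref{cor:contractible}, the homotopy colimit of $R_T(N_0)$ over $T$ is $R(N_0)$.

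Let $\cU\to\cC^{l,l}\times\cJ$ be the right fibration classified by this presheaf. Its objects are triples $(N_0,T,W')$ with $W'\in R_T(N_0)$. We have shown that the functor $\Phi_h\colon\cU\to\cR$ that attaches all the handles is an equivalence on classifying spaces.

\emph{The homotopy.} Let $\Phi_o\colon\cU\to\cR$ send $(N_0,T,W')$ to $(N_0\sqcup S_T,W')$. The morphisms $h$ give a natural transformation $\Phi_h\to\Phi_o$.

Let $\cJ'$ be the poset of pairs $\varnothing\neq T_0\subset T$ with $T\in\cJ$, ordered by enlarging $T$ and shrinking $T_0$. The projection $\cJ'\to\cJ$ is a cocartesian fibration with contractible fibres. Hence $\cU'=\cU\times_\cJ\cJ'\to\cU$ is an equivalence on classifying spaces.

Taking disjoint unions of copies of the diagram
\[\varnothing\xrightarrow{\ h\ }S\xleftarrow{\ c\ }\varnothing\]
gives a functor $(T_0\subset T)\mapsto S_{T\setminus T_0}$ on $\cJ'$. It uses $h$ when $T$ grows and $c$ when $T_0$ shrinks. It comes with a natural transformation to $S_T$, given by $c$ on $T_0$. Taking cartesian lifts along this transformation yields a functor $\Phi_c\colon\cU'\to\cR$ with a natural transformation $\Phi_c\to\Phi_o$. Explicitly, $\Phi_c$ regards $W'$ as a morphism with source $N_0\sqcup S_{T\setminus T_0}$. On classifying spaces, $\Phi_c$ is homotopic to $\Phi_h$ and is therefore an equivalence.

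It remains to see that $\Phi_c$ lands in $\cR_0$. Pick $t\in T_0$, and let $W_t$ be the complement of the good system $P_t$ in $W$. By Lemma~\ref{lem:pi0}\,(iii), the remaining discs are trivial in $(W_t,\partial^+W_t)$. So $W'$ is a boundary connected sum of $W_t$ with copies of $S\times I$, and the copies of $S\times\{0\}$ make up $S_{T\setminus t}$. This manifold has handle dimension $\le l$ relative to $N_0\sqcup S_{T\setminus T_0}$.
\end{proof}

\subsection{Surgery on objects}
\begin{prop}\label{prop:objects}
For $2\le l<n$, the map $\oB\cC^{l,l+1}\to\oB\cC^{l+1,l+1}$ is an equivalence.
\end{prop}

\begin{proof}
By Quillen's Theorem A, it suffices to show that the functor $R=\cC^{l+1,l+1}(N,-)$ on $\cC^{l,l+1}$ has contractible homotopy colimit for every $N$ of handle dimension $\le l+1$.

Choose a handle decomposition of $N$. Let $P^0_t$, for $t\in\bfN$, be disjoint parallel copies of the union of the cocores of the $(l+1)$-handles. For $T\in\cJ$, let $N_T$ be the complement of a tubular neighbourhood of $\bigcup_{t\in T}P_t^0$. Removing one copy removes the $(l+1)$-handles, and every further copy adds trivial $l$-handles. So $N_T$ has handle dimension $\le l$.

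Let $R_T(N_1)$ be the moduli space of $W\in R(N_1)$ together with disjoint cylinders in $(W,\partial^hW)$ on the $P^0_t$, for $t\in T$. This is covariant in $N_1$ and contravariant in $T$. By Lemma~\ref{lem:pi0}\,(i) and Corollary~\ref{cor:contractible}, its homotopy colimit over $T$ is $R(N_1)$.

Tubular neighbourhoods of the cylinders that extend the given ones in $N$ are unique up to contractible choice, as are the $\theta$-structures on them. Their complement has handle dimension $\le l+1$ relative to $N_T$, by Lemma~\ref{lem:complement} and Wall's theorem. So for each fixed $T$, cutting out the cylinders identifies $R_T$ with the corepresentable functor $\cC^{l,l+1}(N_T,-)$, whose homotopy colimit is contractible. Interchanging the two homotopy colimits identifies that of $R$ with $\oB\cJ\simeq*$.
\end{proof}

\section{The proof of Theorem~\ref{thm:main}\,(i)}\label{sec:proof}
Put $\cA=\cC_d^{2,2}$ and $\cA'=\cC_{d+1}^{2,2}$. Let $\cB=\cC_d^{1,2}$, a full subcategory of $\cA$. By Lemma~\ref{lem:genauer} and Theorem~\ref{thm:surgery}, the functor $(-)\times J$ induces an equivalence
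\begin{equation}\label{eq:equivalence}\oB\cA\xrightarrow{\ \simeq\ }\oB\cA'.\end{equation}

The attaching map of a handle of index $\le2$ can be put in product form with respect to $J$, together with its framing and the $\theta$-structure on the handle. This follows from general position and the stability of the low homotopy groups of the orthogonal groups. By induction over handles, every object of $\cA'$ is isomorphic to one of the form $N\times J$ with $N\in\cA$. Likewise, every morphism $N\times J\to\varnothing$ in $\cA'$ is of the form $W\times J$ with $W\in\cA(N,\varnothing)$. We may therefore model $\cA\to\cA'$ by an inclusion of simplicial categories with the same set of objects, and we drop $J$ from the notation for objects.

We argue by induction. \emph{From now on we fix $2\le m\le d-3$ and assume that $\Pi_i(X)=0$ for all $2\le i<m$ and all $d$-manifolds $X$.}

\subsection{The morphism spaces}
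For $W\in\cA(N_0,N_1)$, gluing $h$-cobordisms onto $\partial^hW$ defines a homomorphism
\[\gamma_W\colon\Pi_m(\partial^hW)\lra\pi_m\big(\cA'(N_0,N_1),\cA(N_0,N_1);W\big).\]
Gluing can be done in families of $W$, and it commutes with composing on either side. So $\gamma_W$ is natural with respect to paths in $\cA(N_0,N_1)$ and with respect to composition.

\begin{prop}\label{prop:compare}\
\begin{enumerate}
\item The map $\cA(N_0,N_1)\to\cA'(N_0,N_1)$ is $\min(m-1,d-5)$-connected.
\item If $N_1\in\cB$, then this map is $(m-1)$-connected and $\gamma_W$ is surjective. The kernel of $\gamma_W$ does not change when $N_1$ is forgotten, under the isomorphism $\Pi_m(\partial^hW)\cong\Pi_m(\partial^+W)$. It is trivial if $m\le d-4$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that $N_1=\varnothing$. Let $\cM\subset\cC_d(N_0,\varnothing)$ consist of those $W$ that have handle dimension $\le2$ after gluing on an $h$-cobordism. Let $\cE$ be the classifying space of the category of these manifolds and those $\theta$-embeddings relative to $N_0$ that are homotopy equivalences. The complement of such an embedding is an $h$-cobordism. So isotopy extension gives a fibre sequence
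\begin{equation}\label{eq:fibre1}\oH(\partial^+W)\lra\cM\lra\cE,\end{equation}
in which $\Omega_W\cE$ is the union of the invertible components of $\Emb^\theta(W,W)$. Crossing with $J$ maps \eqref{eq:fibre1} to its analogue in one dimension higher, which we indicate by primes.

The map $\cE\to\cE'$ is surjective on components. It is $(d-3)$-connected by Lemma~\ref{lem:gp} with $k=d+1$ and $p=2$.

Let $W\in\cA(N_0,\varnothing)$. Put $X=\partial^+W$ and $X'=\partial^+(W\times J)=X\times J\cup W\times\partial J$. The map on fibres is the composite
\begin{equation}\label{eq:Hmap}\oH(X)\lra\oH(X\times J)\lra\oH(X').\end{equation}
The manifold $X'$ is obtained from $X\times J$ by attaching handles of index at least $d-1$, dual to those of the two copies of $W$. Their cocores have dimension at most $2$. By Theorem~\ref{thm:disj}\,(ii), the second map in \eqref{eq:Hmap} is $(d-3)$-connected on base point components. Both maps are bijective on $\pi_0$.

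It follows that $\cM\to\cM'$ is bijective on $\pi_0$, and hence so is $\cA(N_0,\varnothing)\to\cA'(N_0,\varnothing)$. It also follows that this map is surjective on fundamental groups, and that both maps in
\begin{equation}\label{eq:twomaps}\Pi_i(X)\lra\pi_i\big(\oH(X'),\oH(X)\big)\lra\pi_i(\cM',\cM;W)\end{equation}
are bijective for $2\le i\le d-4$ and surjective for $i=d-3$. This proves the proposition for $N_1=\varnothing$.

In general, forgetting $N_1$ gives a fibre sequence
\begin{equation}\label{eq:fibre2}\Emb^\theta(N_1,X)\lra\cA(N_0,N_1)\lra\cA(N_0,\varnothing).\end{equation}
Let $N_1$ have handle dimension $\le p$, with $p\in\{1,2\}$. On fibres, crossing with $J$ is the composite
\begin{equation}\label{eq:Embmap}\Emb^\theta(N_1,X)\lra\Emb^\theta(N_1\times J,X\times J)\lra\Emb^\theta(N_1\times J,X').\end{equation}
The first map is $(d-2p-1)$-connected by Lemma~\ref{lem:gp}. The second is $(d-p-2)$-connected, by general position with respect to the cocores above. For $p=2$ this proves (i).

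For $p=1$ the composite is $(d-3)$-connected, so forgetting $N_1$ is injective on the $m$th relative homotopy groups. Moreover $\Pi_m(\partial^hW)\cong\Pi_m(X)$ by Lemma~\ref{lem:tau}\,(i). So (ii) follows from the case $N_1=\varnothing$.
\end{proof}

\subsection{The homological argument}
Consider the $\cA$-bimodule of relative chains
\[L(N_0,N_1)=C_*\big(\cA'(N_0,N_1),\cA(N_0,N_1)\big).\]
Its homology vanishes below degree $e=\min(m,d-4)$. In what follows, tensor products over categories are derived, and $\bfZ$ denotes the constant module. In $\bfZ\otimes_\cA L\otimes_\cA\bfZ$, the left tensor product is taken over $N_0$ and the right one over $N_1$.

\begin{lem}\label{lem:linearise}
We have $H_m(\bfZ\otimes_\cA L\otimes_\cA\bfZ)=0$.
\end{lem}

\begin{proof}
Compute $C_*(\oB\cA')$ by the bar complex. Filter it by letting $F_s$ be spanned by the words with at most $s$ letters outside the chains of $\cA$. Then $F_0=C_*(\oB\cA)$, and $F_1/F_0$ is the suspension of $\bfZ\otimes_\cA L\otimes_\cA\bfZ$. The quotient $F_s/F_{s-1}$ is a bar construction involving $s$ suspended copies of $L$, so it has no homology below degree $s(e+1)$.

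Since $d\ge7$, we have $m+2<2(e+1)$. Hence $H_{m+1}(F_1/F_0)$ injects into $H_{m+1}(\oB\cA',\oB\cA)$, which vanishes by \eqref{eq:equivalence}.
\end{proof}

For $N\in\cA$, let $Z(N)$ be the homotopy colimit of $\cA(N,-)$ over $\cB$. Let $\widetilde Z(N)$ be its reduced chain complex.

\begin{lem}\label{lem:thin}
Every $W\in\cA(N,\varnothing)$ is a composite of a restriction morphism $N\to Q$ with $Q\in\cB$ and a morphism in $\cA(Q,\varnothing)$. Consequently, $Z(N)$ is connected.
\end{lem}

\begin{proof}
In a handle decomposition of $W$ with indices $\le2$, the attaching spheres meet $N\times\{1\}$ in a complex of dimension at most $1$. Let $Q$ be a regular neighbourhood of this complex.

For the second claim, note that $Z(N)$ is the classifying space of the category of morphisms from $N$ to objects of $\cB$. Every object maps to one with target $\varnothing$. By the first claim, the latter receives a map from a restriction morphism $N\to Q$. This in turn maps to the restriction morphism $N\to\varnothing$.
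\end{proof}

\begin{prop}\label{prop:criterion}
Suppose that
\begin{enumerate}[label=(\alph*)]
\item $\tau\colon\Pi_m(\partial^hW)\to\Pi_m(M)$ vanishes on the kernel of $\gamma_W$ for all $W\in\cA(N_0,Q)$ with $Q\in\cB$, and
\item $H_m(\bfZ\otimes_\cA L\otimes_\cA\widetilde Z)=0$.
\end{enumerate}
Then $\Pi_m(M)=0$.
\end{prop}

\begin{proof}
We have $L\otimes_\cB\bfZ\simeq L\otimes_\cA C_*Z$. So there is an exact sequence
\[H_m(\bfZ\otimes_\cA L\otimes_\cA\widetilde Z)\lra H_m(\bfZ\otimes_\cA L\otimes_\cB\bfZ)\lra H_m(\bfZ\otimes_\cA L\otimes_\cA\bfZ).\]
Its middle term vanishes by (b) and Lemma~\ref{lem:linearise}.

For $Q\in\cB$, the complex $L(N_0,Q)$ has no homology below degree $m$ by Proposition~\ref{prop:compare}\,(ii). So the middle term is the quotient of $\bigoplus_{N_0\in\cA,\,Q\in\cB}H_mL(N_0,Q)$ that identifies each class with its precomposites with morphisms of $\cA$ and its postcomposites with morphisms of $\cB$. By the relative Hurewicz theorem, $H_mL(N_0,Q)$ is the sum over the components $W$ of the coinvariants of the target of $\gamma_W$ under the fundamental group.

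As $\gamma_W$ is surjective, (a) shows that $\tau\circ\gamma_W^{-1}$ is a well-defined homomorphism to $\Pi_m(M)$. Both $\gamma_W$ and $\tau$ are natural in $\theta$-diffeomorphisms of $W$. They are also natural in the inclusions of $\partial^hW$ into the horizontal boundary of a composite. So these homomorphisms descend to
\[0=H_m(\bfZ\otimes_\cA L\otimes_\cB\bfZ)\lra\Pi_m(M).\]
This map is surjective. To see this, take $N_0=Q=\varnothing$ and $W=M^{(2)}\times I$. Then $\partial^hW$ contains $M^{(2)}$, on which $\tau$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(i)]
Let $m\le d-4$. Condition (a) holds by Proposition~\ref{prop:compare}\,(ii). Condition (b) holds because $L$ has no homology below degree $m$ and $Z(N)$ is connected. So $\Pi_m(M)=0$. The connected $d$-manifold $M$ was arbitrary, and $\Pi_m$ turns disjoint unions into products. This completes the induction, and $\Pi_i$ vanishes for all $i\le d-4$.
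\end{proof}

\section{The proof of Theorem~\ref{thm:main}\,(ii)}\label{sec:last}
By the first part, the standing assumption of Section~\ref{sec:proof} holds for $m=d-3$. We verify the two conditions of Proposition~\ref{prop:criterion} for this value of $m$.

\subsection{The first condition}
\begin{lem}\label{lem:conda}
If $M$ is simply connected, then condition (a) holds for $m=d-3$.
\end{lem}

\begin{proof}
We first reduce to the case where $W$ is simply connected and $Q=\varnothing$. Since $M$ is simply connected, we can make $W$ simply connected by attaching $1$- and $2$-handles over which the $\theta$-structure extends. By Lemma~\ref{lem:thin}, this amounts to choosing a new outgoing boundary in $\cB$ and postcomposing with a morphism to $\varnothing$. Changing the outgoing boundary does not affect the kernel of $\gamma_W$, by Proposition~\ref{prop:compare}\,(ii). Postcomposition maps kernel to kernel and is compatible with $\tau$.

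So let $W\in\cA(N_0,\varnothing)$ be simply connected. We show that both maps in \eqref{eq:twomaps} are injective for $i=d-3$.

The manifold $X\times J$ is simply connected. Apply Theorem~\ref{thm:disj}\,(iv) to the cocores of the $(d-1)$-handles of $X'$ one at a time, and Theorem~\ref{thm:disj}\,(ii) to the remaining handles. This shows that $\oH(X\times J)\to\oH(X')$ is $(d-2)$-connected. So the first map in \eqref{eq:twomaps} is bijective.

For the second map, it suffices by \eqref{eq:fibre1} to show that
\[\pi_{d-2}(\cM',\cM)\lra\pi_{d-2}(\cE',\cE)=\pi_{d-3}\big(\Emb^\theta(W\times J,W\times J),\Emb^\theta(W,W)\big)\]
is surjective. Let $W_1\subset W$ be the union of $N_0\times I$ with the handles of index $\le1$. Let $Q_1\subset\partial^+W_1$ be the attaching region of the $2$-handles. Attaching these handles defines a map $\Emb^\theta(Q_1,\partial^+W_1)\to\cM$ that is compatible with crossing with $J$.

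Given two $2$-handles, possibly equal, choose a crossing change of their attaching circles in the connected manifold $\partial^+W_1$. It has $d-2$ parameters, so its lifts give classes in $\pi_{d-2}(\cM',\cM)$. View the crossing change as a $(d-3)$-parameter family of regular homotopies. The images of the two classes in $\pi_{d-2}(\cE',\cE)$ are obtained by inserting the traces of these regular homotopies into a collar of $\partial^+W_1$. The traces have exactly one double point. So the images are the two lifts of a crossing change in $W$ between the cores of the given handles. As $W$ is simply connected, there is only one class of paths between these cores. By Lemma~\ref{lem:gp}\,(ii), the images generate.
\end{proof}

\subsection{The second condition}
The idea is that the lowest homology group of $L$ is bilinear in the $2$-handles of the outgoing boundary, whereas $H_1Z$ is at most linear in them.

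An embedding $f\colon N\to N'$ induces maps $f_*\colon\cA(N,Q)\to\cA(N',Q)$ and $f^*\colon L(N_0,N')\to L(N_0,N)$ through its restriction morphism. For $N\in\cA$, remove neighbourhoods of two disjoint trivial $(d-3)$-discs at the boundary of $N$, singly or together. This gives
\[N^1=N\natural V_1,\qquad N^2=N\natural V_2,\qquad N^{12}=N\natural V_1\natural V_2,\]
with $V_i\cong S^2\times D^{d-2}$. We have the inclusions of summands $N\to N^i\to N^{12}$. The embeddings $N^{12}\subset N^i\subset N$ are compatible retractions of these, up to isotopy.

\begin{lem}\label{lem:linear}
The group $H_1Z(N^{12})$ is generated by the images of $H_1Z(N^1)$ and $H_1Z(N^2)$.
\end{lem}

\begin{proof}
We show for $Q\in\cB$ that the map
\[\cA(N^1,Q)\cup^h_{\cA(N,Q)}\cA(N^2,Q)\lra\cA(N^{12},Q)\]
is $1$-connected. The claim then follows by taking homotopy colimits over $Q$, since $Z(N)$ is connected.

The four spaces have the same components. Indeed, the attaching circles of a handle decomposition and $Q$ can be moved off the $V_i$ by general position, which gives surjectivity, and the retractions give injectivity. Fix $W\in\cA(N,Q)$ with images $W^i$ and $W^{12}$. Denote the fundamental groups at these points by $G$, $G^i$, and $G^{12}$.

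The retractions give commuting idempotents $e_i\colon G^{12}\to G^i\to G^{12}$. For $x\in G^{12}$, the element $x\cdot e_1(x)^{-1}\cdot e_1e_2(x)\cdot e_2(x)^{-1}$ lies in the kernel of $G^{12}\to G^1\times G^2$. So it suffices to show that this kernel is trivial. As the square of retractions is split, the kernel is $\pi_1$ of its total fibre. By \eqref{eq:fibre1} and \eqref{eq:fibre2}, we may check the vanishing of this group separately for three split squares.

\begin{itemize}
\item \emph{The square $\oH(\partial^+W^\bullet)$.} The manifolds $\partial^+W^\bullet$ are obtained from $\partial^+W$ by removing two disjoint $(d-3)$-discs. By Theorem~\ref{thm:disj}\,(ii) with $r=1$ and $p=q_1=d-3$, the square is $2$-cartesian on base point components.
\item \emph{The square of the spaces $\cE$.} Up to homotopy, $W^i$ is $W\vee S^2$ and $W^{12}$ is $W\vee S^2\vee S^2$. So the square $W^\bullet$ is $3$-cartesian by the Blakers--Massey theorem. By Lemma~\ref{lem:gp}, the group in question is contained in $\pi_0$ of the total fibre of the square $\Map_{/M}(W,W^\bullet)$ of maps relative to $N$. This total fibre is connected, because $(W,N)$ has cells of dimension at most $2$.
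\item \emph{The square $\Emb^\theta(Q,\partial^+W^\bullet)$.} By Lemma~\ref{lem:gp}, it agrees in low degrees with $\Map_{/M}(Q,W^\bullet)$. The total fibre of the latter is $1$-connected, because $Q$ has cells of dimension at most $1$.\qedhere
\end{itemize}
\end{proof}

\begin{lem}\label{lem:condb}
Condition (b) holds for $m=d-3$.
\end{lem}

\begin{proof}
The homology of $L$ starts in degree $d-4$, and that of $\widetilde Z$ in degree $1$. So the group in (b) is generated by classes $\xi\otimes y$ with $\xi\in H_{d-4}L(N_0,N)$ and $y\in H_1Z(N)$. For embeddings $f$, these satisfy $f^*\xi'\otimes y=\xi'\otimes f_*y$.

The map $\cA(N_0,\varnothing)\to\cA'(N_0,\varnothing)$ and the second map in \eqref{eq:Embmap} are $(d-4)$-connected. By \eqref{eq:fibre2} and Lemma~\ref{lem:gp}\,(ii), we may therefore assume that $\xi$ is a lift of a crossing change of $N\subset\partial^+W$ along a path between two $2$-handles. Moreover, we are free to choose the crossing change for each path.

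Extend $N\subset\partial^+W$ to $N^{12}\subset\partial^+W$ by adding small unknotted copies of $V_1$ and $V_2$ near the two ends of the path. Let $f\colon N\to N^{12}$ be obtained from the standard inclusion by sliding the first handle over $V_1$ and the second over $V_2$. If the two handles coincide, slide this handle over both. Since the $V_i$ are unknotted, the composite of $f$ with $N^{12}\subset\partial^+W$ is isotopic to the given embedding of $N$.

Choose a crossing change between $V_1$ and $V_2$ along the path. It restricts along $f$ to a crossing change of $N$ along the path. So we may take $\xi=f^*\xi'$, where $\xi'\in H_{d-4}L(N_0,N^{12})$ is a lift of the crossing change between $V_1$ and $V_2$. Restricted along either inclusion $\iota_i\colon N^i\to N^{12}$, this family has no double point, so $\iota_i^*\xi'=0$.

By Lemma~\ref{lem:linear}, we can write $f_*y=\iota_{1*}y_1+\iota_{2*}y_2$. Hence
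\[\xi\otimes y=\xi'\otimes f_*y=\iota_1^*\xi'\otimes y_1+\iota_2^*\xi'\otimes y_2=0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(ii)]
By Lemmas~\ref{lem:conda} and~\ref{lem:condb}, Proposition~\ref{prop:criterion} applies with $m=d-3$. So $\Pi_{d-3}(M)=0$.
\end{proof}

\begin{rem}\label{rem:final}
Simple connectivity is used only in Lemma~\ref{lem:conda}. There it makes the group $\pi_{d-3}\CE(D^2,X')$ vanish, which in general is the reduced group ring of $\pi_1X'$. We have not been able to account for the classes of \cite[Thm\,C]{LFM} in terms of this group. We make no claim here about $\pi_{d-4}(\oC(M\times J),\oC(M))$ for other fundamental groups.
\end{rem}

\end{document}
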